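\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\br}{\mathbb{R}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\angles}[1]{\langle #1\rangle}
\newcommand{\dsigma}{\,\mathrm{d}\sigma}
\newcommand{\domega}{\,\mathrm{d}\omega}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
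\numberwithin{equation}{section}

\begin{document}

\subjclass[2020]{42B20, 42B25, 46E40}
\keywords{vector-valued, two weights, singular integral, testing conditions, stopping cubes}
\title[Two weight inequality for vector-valued singular integrals]{Two weight inequality for vector-valued singular integrals by $L^\infty$ testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a singular integral on $\br^d$ whose kernel $K(x,y)$ has a singularity of order $n$ and maps a Banach space $X$ to a Banach space $Y$. Let $1<p\leq q<\infty$, and let the measures $\sigma$ and $\omega$ satisfy the Muckenhoupt condition. We prove that $T(\,\cdot\,\sigma):L^p_X(\sigma)\to L^q_Y(\omega)$ is bounded if and only if it satisfies the direct and the dual $L^\infty$ testing conditions, provided that $K$ has more than $n/(p-1)$ derivatives in $x$ and more than $n(q-1)$ derivatives in $y$. The Banach spaces are arbitrary, and no positivity, doubling or energy condition is assumed. For $p=q$, the statement fails below these thresholds of smoothness.

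For measures without common point masses, the $L^\infty$ testing conditions alone characterize the two-weight inequality for the vector Riesz transform in every dimension, for its smooth maximal and variational truncations, and for the lattice maximal operator.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}
\begin{tabular}{c l}
$Q$, $\ell(Q)$ & A half-open cube parallel to the axes, and its side length.\\
$\hat Q$ & The parent of a dyadic cube $Q$.\\
$\angles{f}_Q$ & The average $\sigma(Q)^{-1}\int_Q f\dsigma$.\\
$\Theta(Q)$ & The density $\sigma(Q)/\ell(Q)^n$.\\
$L^p_X(\sigma)$ & The Lebesgue--Bochner space.\\
$\abs{\,\cdot\,}$ & The norm of a vector or of an operator.\\
$\osc_Q h$ & The oscillation $\sup_{x,x'\in Q}\abs{h(x)-h(x')}$.\\
$\chi$ & A smooth non-increasing function with $1_{[0,1]}\leq\chi\leq1_{[0,2]}$.\\
$\lesssim$ & An inequality up to a constant depending on $d,n,p,q$.
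\end{tabular}

\section{Introduction and the main results}

Let $X$ and $Y$ be real Banach spaces, let $\sigma$ and $\omega$ be locally finite Borel measures on $\br^d$, and let $1<p\leq q<\infty$. We consider the operator and its adjoint
\[
T(f\sigma)(x):=\int K(x,y)f(y)\dsigma(y),\qquad
T^*(g\omega)(y):=\int K(x,y)^*g(x)\domega(x).
\]
The two-weight problem asks for a description of the norm
\[
\fN:=\norm{T(\,\cdot\,\sigma)}_{L^p_X(\sigma)\to L^q_Y(\omega)}.
\]
We fix the order $n>0$ of the singularity. The Calder\'on--Zygmund case is $n=d$.

\begin{definition}[Kernels]
Let $m,m^*\geq1$ be integers. A \emph{kernel of smoothness $(m,m^*)$} is a bounded function $K:\br^d\times\br^d\to\mathcal L(X,Y)$ that vanishes when $\abs{x-y}$ is large and has continuous derivatives satisfying
\begin{equation}\label{eq_kernel}
\begin{aligned}
\abs{\nabla_x^jK(x,y)}&\leq\abs{x-y}^{-n-j}&&\text{for }0\leq j\leq m,\\
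\abs{\nabla_y^jK(x,y)}&\leq\abs{x-y}^{-n-j}&&\text{for }0\leq j\leq m^*.
\end{aligned}
\end{equation}
\end{definition}

Thus we work with smooth truncations of singular integrals, as is usual in the two-weight theory. No estimate depends on the truncation.

Let $\fT$ and $\fT^*$ be the least constants in \emph{the direct and the dual $L^\infty$ testing conditions}
\begin{subequations}\label{eq_testing}
\begin{align}
\norm{1_QT(1_Qf\sigma)}_{L^q_Y(\omega)}&\leq\fT\,\norm{f}_{L^\infty_X(\sigma)}\,\sigma(Q)^{1/p},\\
\norm{1_QT^*(1_Qg\omega)}_{L^{p'}_{X^*}(\sigma)}&\leq\fT^*\norm{g}_{L^\infty_{Y^*}(\omega)}\,\omega(Q)^{1/q'},
\end{align}
\end{subequations}
which are required for all cubes $Q$. The \emph{Muckenhoupt constant} is
\[
\fA:=\sup_Q\frac{\sigma(Q)^{1/p'}\omega(Q)^{1/q}}{\ell(Q)^n}.
\]
If $\fA$ is finite, then the measures have no common point masses.

\begin{theorem}[Two-weight inequality for singular integrals is characterized by $L^\infty$ testing]\label{thm_main}
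Let $1<p\leq q<\infty$, and let $X$ and $Y$ be Banach spaces. Let $K$ be a kernel of smoothness $(m,m^*)$, where
\begin{equation}\label{eq_threshold}
m>\frac{n}{p-1}\qquad\text{and}\qquad m^*>n(q-1).
\end{equation}
Then, for all locally finite Borel measures $\sigma$ and $\omega$,
\[
\max\{\fT,\fT^*\}\leq\fN\lesssim\fT+\fT^*+\fA.
\]
The implicit constant depends only on $d,n,p,q$.
\end{theorem}

For non-degenerate kernels the term $\fA$ can be dropped. The main example is the vector Riesz transform, whose truncations $\mathcal R_{a,b}$, $0<a<b<\infty$, have the kernels
\[
\Big(\chi\Big(\frac{\abs{x-y}}{b}\Big)-\chi\Big(\frac{\abs{x-y}}{a}\Big)\Big)\frac{x-y}{\abs{x-y}^{n+1}}:X\to X^d.
\]
For $d=n=1$, this is the Hilbert transform.

\begin{corollary}[Riesz transforms]\label{cor_riesz}
Let $n\geq1$ and $1<p\leq q<\infty$. Let $X$ be a Banach space, and assume that $\sigma$ and $\omega$ have no common point masses. Then
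\[
\sup_{a<b}\fN(\mathcal R_{a,b})\eqsim\sup_{a<b}\big(\fT(\mathcal R_{a,b})+\fT^*(\mathcal R_{a,b})\big).
\]
\end{corollary}

Since the target space is arbitrary, Theorem \ref{thm_main} also applies to sublinear operators such as maximal truncations, variation operators and the lattice maximal operator. These are treated in Section \ref{sec_corollaries}.

Testing conditions were introduced for positive operators, see Sawyer \cite{sawyer}. H\"anninen \cite{hanninen} showed that in the vector-valued setting they take the form \eqref{eq_testing}: he proved that $L^\infty$ testing characterizes positive dyadic operators from a Banach lattice $X$ to a Banach lattice $Y$, when $X$ and $Y^*$ have the Hardy--Littlewood property. In the unweighted case, H\"anninen and Hyt\"onen \cite{hh} characterized operator-valued paraproducts on UMD spaces in the same way. Theorem \ref{thm_main} carries this principle over to singular integrals with two weights, and it needs neither an order structure nor the UMD property.

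For scalar-valued singular integrals, the closest earlier results are the following.
\begin{itemize}
\item For the Hilbert transform and $p=q=2$, the Poisson $A_2$ condition and testing on indicators suffice, by Lacey, Sawyer, Shen, and Uriarte-Tuero \cite{lssu}, Lacey \cite{lacey}, and Hyt\"onen \cite{hytonen}. This is sharper than Corollary \ref{cor_riesz} in that case. Testing on bounded functions appears in early versions of \cite{lssu}.
\item For $d\geq2$ and $p=q=2$, Sawyer, Shen, and Uriarte-Tuero \cite{ssu} proved a testing theorem under additional energy conditions. Li, Shen, Sawyer, and Wick \cite{lssw} removed them for Riesz transforms when one measure is supported on a $C^{1,\mathrm{Dini}}$ curve.
\item For $p=q\neq2$, testing on indicators is insufficient even for doubling measures, by Alexis, Luna-Garcia, Sawyer, and Uriarte-Tuero \cite{alsu}. Quadratic testing conditions were used by Vuorinen \cite{vuorinen} for dyadic shifts, and by Sawyer and Wick \cite{sw} for smooth kernels and doubling measures.
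\item Lacey, Sawyer, and Uriarte-Tuero \cite{lsu} used testing on bounded functions for maximal singular integrals, with one of the measures doubling.
\end{itemize}

Next, we show that the numbers in \eqref{eq_threshold} are the correct thresholds.

\begin{theorem}[The smoothness assumption is sharp]\label{thm_sharp}
Let $1<p=q<\infty$ and $X=Y=\br$. Assume that $m<n/(p-1)$ or $m^*<n(p-1)$. Then there are non-negative kernels of smoothness $(m,m^*)$ and pairs of measures such that $\fT+\fT^*+\fA\lesssim1$ while $\fN$ is arbitrarily large.
\end{theorem}

A different counterexample to a testing theorem for a specially constructed kernel was given by Grigoriadis and Paparizos \cite{gp}.

We end the introduction by describing the proof of Theorem \ref{thm_main}. As in \cite{hanninen}, and going back to \cite{lssu}, the two functions in the dual pairing are decomposed by parallel stopping cubes. We combine this with Tolsa's decomposition for non-doubling measures \cite{tolsa} and the random dyadic systems of Nazarov, Treil, and Volberg \cite{ntv}. This reduces the theorem to the interaction of a small atom of $g$ with all the stopping generations of $f$ above it. For the Hilbert transform, that term is controlled in \cite{lssu} by the monotonicity of the kernel and by orthogonality, and we have neither.

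We replace each generation by a Taylor polynomial. This is possible on cubes that carry enough $\sigma$-measure, and on the other cubes the Muckenhoupt condition improves by itself. The testing condition bounds the norms of the polynomials in $\ell^q$, but many of them may live on the same set. The main new step, Proposition \ref{prop_polynomials}, shows that they can be summed nevertheless. To each polynomial we attach the dimension of a space of polynomials that $\omega$ barely detects. After summable errors are removed, polynomials with the same dimension have lacunary sizes wherever they overlap. Polynomials enter the two-weight theory in a different way through the weighted Alpert wavelets of Rahm, Sawyer, and Wick \cite{rsw}.

\section{Preliminaries}\label{sec_preliminaries}

We abbreviate $Tf:=T(f\sigma)$. The norms $\norm{\cdot}_p$ and $\norm{\cdot}_{p'}$ of functions refer to $\sigma$, and the norms $\norm{\cdot}_q$ and $\norm{\cdot}_{q'}$ refer to $\omega$. Since $p\leq q$, sequences satisfy $\norm{x}_{\ell^q}\leq\norm{x}_{\ell^p}$ and $\sum\abs{x_iy_i}\leq\norm{x}_{\ell^p}\norm{y}_{\ell^{q'}}$. We often use the Muckenhoupt condition in the form
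\begin{equation}\label{eq_muck}
\Theta(Q)\,\omega(Q)^{1/q}\leq\fA\,\sigma(Q)^{1/p}.
\end{equation}

\subsection{Stopping cubes and atoms}
Let $\cd$ be a dyadic system and $F_0\in\cd$. Let $f$ be an $X$-valued function that is supported on $F_0$, has $\int f\dsigma=0$, and is constant on all the cubes of $\cd$ of some fixed size. Cubes of zero $\sigma$-measure are ignored in this subsection. We write
\[
\alpha_F:=\angles{\abs f}_F,\qquad a_F:=\alpha_F\,\sigma(F)^{1/p}.
\]
Let $\cf$ be the family starting at $F_0$ in which the children $\ch(F)$ of $F$ are the maximal cubes $F'\subsetneq F$ with $\alpha_{F'}>2\alpha_F$. This family is finite. Let $\pi(Q)$ be the minimal cube of $\cf$ containing $Q\subseteq F_0$. The sets $E(F):=F\setminus\bigcup\ch(F)$ are disjoint, $\sigma(E(F))\geq\frac12\sigma(F)$, and $\abs f\leq2\alpha_F$ on $E(F)$. By the boundedness of the dyadic maximal operator $M^\sigma$,
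\begin{equation}\label{eq_carleson}
\sum_{F\in\cf}a_F^p\lesssim\norm f_p^p.
\end{equation}

Let $c_Q$ be the sum of $\int_{F'}\abs f\dsigma$ over the cubes $F'\in\cf\setminus\{F_0\}$ with $\hat F'=Q$. If $\pi(P)=F$, then
\begin{equation}\label{eq_packing}
\sum_{Q\subseteq P:\,\pi(Q)=F}c_Q\leq\int_P\abs f\dsigma\leq2\alpha_F\sigma(P).
\end{equation}

\begin{lemma}[Spreading of the large values, after \cite{tolsa}]\label{lem_spread}
Let $F\in\cf$. There are functions $\phi_{F'}$, $F'\in\ch(F)$, supported on $\hat F'$, such that
\[
\int\phi_{F'}\dsigma=\int_{F'}f\dsigma,\qquad
\norm{\phi_{F'}}_\infty\leq\frac{2}{\sigma(\hat F')}\int_{F'}\abs f\dsigma,\qquad
\sum_{F'\in\ch(F)}\abs{\phi_{F'}}\leq8\alpha_F.
\]
\end{lemma}

\begin{proof}
Consider the cubes $P$ with $\pi(P)=F$ and $c_P>0$. Going from small cubes to large ones, define
\[
H_P:=\Big\{x\in P:\sum_{Q\subsetneq P}\frac{c_Q}{\sigma(H_Q)}1_{H_Q}(x)\leq4\alpha_F\Big\}.
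\]
By \eqref{eq_packing} and Chebyshev's inequality, $\sigma(H_P)\geq\frac12\sigma(P)$, so that $c_P/\sigma(H_P)\leq4\alpha_F$. Considering the largest $P$ with $x\in H_P$, we see that $\sum_Pc_P1_{H_P}(x)/\sigma(H_P)\leq8\alpha_F$. For $P=\hat F'$, let $\phi_{F'}:=\sigma(H_P)^{-1}1_{H_P}\int_{F'}f\dsigma$.
\end{proof}

For $F\in\cf$ and $F'\in\cf\setminus\{F_0\}$, define
\[
f^0_F:=f1_{E(F)}+\sum_{F'\in\ch(F)}\phi_{F'}-\angles f_F1_F,\qquad
f^1_{F'}:=\angles f_{F'}1_{F'}-\phi_{F'}.
\]
These functions have integral zero, they add up to $f$, and $\abs{f_F^0}\leq11\alpha_F$. We set $f^0_S:=0$ and $a_S:=0$ for $S\notin\cf$. The \emph{atom} on $S\in\cd$ and its size are
\[
f_S:=f_S^0+\sum_{F':\,\hat F'=S}f^1_{F'},\qquad
b_S:=11\Big(a_S+\sum_{F':\,\hat F'=S}a_{F'}\Big).
\]

\begin{lemma}[Atomic decomposition]\label{lem_atoms}
We have $f=\sum_Sf_S$, where $f_S$ is supported on $S$, $\int f_S\dsigma=0$, $\norm{f_S}_p\leq b_S$, and $\sum_Sb_S^p\lesssim\norm f_p^p$. Moreover,
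\begin{equation}\label{eq_bessel}
\sum_{S:\,b_S>0}\Big(\frac1{b_S}\int h\abs{f_S}\dsigma\Big)^{p'}\lesssim\norm h_{p'}^{p'}\qquad\text{for every }h\geq0,
\end{equation}
and $\norm{\sum_{S\in\ca}f_S}_p^p\lesssim\sum_{S\in\ca}b_S^p$ for every $\ca\subseteq\cd$.
\end{lemma}

\begin{proof}
The first sentence follows from Lemma \ref{lem_spread} and \eqref{eq_carleson}. Both $\int h\abs{f^0_F}\dsigma$ and $\int h\abs{f^1_F}\dsigma$ are at most a constant times $a_F\,\sigma(F)^{1/p'}\inf_FM^\sigma h$. Hence the left-hand side of \eqref{eq_bessel} is at most a constant times $\sum_F\int_{E(F)}(M^\sigma h)^{p'}\dsigma$. The last assertion follows from \eqref{eq_bessel} by duality.
\end{proof}

\subsection{Testing on one generation}\label{sec_generation}
Fix $\ca\subseteq\cd$. We regroup $\sum_{S\in\ca}f_S=\sum_Q\varphi_Q$, where
\[
\varphi_Q:=1_\ca(Q)\Big(f^0_Q-\sum_{F':\,\hat F'=Q}\phi_{F'}\Big)+1_{\cf\setminus\{F_0\}}(Q)\,1_\ca(\hat Q)\,\angles f_Q1_Q.
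\]
The function $\varphi_Q$ is supported on $Q$, and $\norm{\varphi_Q}_\infty\leq12\alpha_Q1_\cf(Q)+2c_Q/\sigma(Q)$. Together with Lemma \ref{lem_spread} and the geometric growth of $\alpha_F$, this gives
\begin{equation}\label{eq_pieces}
\sum_Q\norm{\varphi_Q}_\infty^p\sigma(Q)\lesssim\norm f_p^p,\qquad
\sum_{Q:\,\pi(Q)\supseteq F}\abs{\varphi_Q}\leq40\alpha_F\quad(F\in\cf).
\end{equation}
For $F\in\cf$ and $F'\in\ch(F)$, define
\[
v_F:=1_F\Big|T\Big(1_F\sum_{Q\supseteq F}\varphi_Q\Big)\Big|+\sum_{Q\subsetneq F:\,\pi(Q)=F}1_Q\abs{T\varphi_Q},\qquad
\psi_{F'}:=1_{F\setminus F'}\sum_{Q\supsetneq F'}\varphi_Q.
\]
Note that $\abs{\psi_{F'}}\leq40\alpha_F$.

\begin{lemma}[Consequences of the direct testing condition]\label{lem_generation}
For every $F\in\cf$,
\[
\norm{v_F}_q\lesssim\fT a_F,\qquad
\sum_{F'\in\ch(F)}\norm{1_{F'}T\psi_{F'}}_q^q\lesssim\fT^qa_F^q.
\]
\end{lemma}

\begin{proof}
The first term of $v_F$ is estimated by testing and \eqref{eq_pieces}. We pair the second term with $h\geq0$, $\norm h_{q'}=1$. By testing, the result is at most
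\[
2\fT\sum_{Q:\,\pi(Q)=F}c_Qt_Q,\qquad t_Q:=\sigma(Q)^{-1/p'}\norm{1_Qh}_{q'}.
\]
Since $p'\geq q'$, the maximal cubes in this sum with $t_Q>t$ have total $\sigma$-measure at most $t^{-p'}$. By \eqref{eq_packing},
\[
\sum_Qc_Qt_Q\leq2\alpha_F\int_0^\infty\min\{\sigma(F),t^{-p'}\}\,\mathrm dt=2p\,a_F.
\]

On $F'$, we have $\abs{T\psi_{F'}}\leq v_F+\abs{T(1_{F'}\sum_{Q\supsetneq F'}\varphi_Q)}$. The last term has $L^q(F',\omega)$ norm at most $40\fT\alpha_F\sigma(F')^{1/p}$, and the cubes $F'$ are disjoint.
\end{proof}

\subsection{Random dyadic systems}
We may assume that $m$ and $m^*$ are the least integers satisfying \eqref{eq_threshold}. That condition says that $n+m>np'$ and $n+m^*>nq$. Fix $\gamma>0$ such that
\begin{equation}\label{eq_gamma}
4\gamma(n+1)\leq1,\qquad(1-2\gamma)(n+m)>np',\qquad(1-2\gamma)(n+m^*)>nq.
\end{equation}

Let $\cd$ and $\cd'$ be independent randomly shifted dyadic systems, as in \cite{ntv}. In each system the cubes of a given size form a uniformly translated lattice, and almost surely every bounded set is contained in a single cube. Let $r\geq1$ be an integer. A cube $G\in\cd'$ is \emph{good} if
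\begin{equation}\label{eq_good}
\dist(G,\partial Q)\geq\ell(G)^\gamma\ell(Q)^{1-\gamma}\quad\text{for all $Q\in\cd$ with $\ell(Q)>2^r\ell(G)$}.
\end{equation}
Good cubes of $\cd$ are defined symmetrically. Given its own system, a cube fails to be good with probability $\lesssim\sum_{i>r}2^{-i\gamma}\lesssim2^{-r\gamma}$.

For $0<\eta<1$ and $G\in\cd'$, let $\Delta_G$ be the set of points within the distance $\eta2^r\ell(G)$ from the boundary of some cube of $\cd$ of side length $\ell(G)/2$. Given $\cd'$, a fixed point belongs to $\Delta_G$ with probability $\lesssim2^r\eta$.

\section{Weighted characterization}\label{sec_proof}
In this section we prove Theorem \ref{thm_main}, using one proposition that is proved in Section \ref{sec_polynomials}. The lower bound for $\fN$ is immediate. For the upper bound, assume that $\fA<\infty$. The kernel is bounded and supported near the diagonal, so covering $\br^d$ by cubes of one large size shows that $\fN<\infty$.

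\subsection{Reduction to good atoms}
We estimate $\angles{Tf,g}:=\int\angles{T(f\sigma),g}\domega$ for simple functions $f$ and $g$ with bounded supports and values in $X$ and $Y^*$. Take a cube containing both supports, and subtract from $f$ and $g$ their averages on it, with respect to $\sigma$ and $\omega$. This at most doubles their norms, and the subtracted terms are controlled by testing. Thus it suffices to prove that
\begin{equation}\label{eq_goal}
\abs{\angles{Tf,g}}\leq C(\fT+\fT^*+\fA)+\tfrac18\fN
\end{equation}
when $\int f\dsigma=0$, $\int g\domega=0$, $\norm f_p\leq1$ and $\norm g_{q'}\leq1$.

Replace $f$ by its conditional expectation, with respect to $\sigma$, on the cubes of $\cd$ of side length $2^{-N}$. Do the same for $g$ with $\omega$ and $\cd'$. By martingale convergence and $\fN<\infty$, the expected change in the pairing tends to zero as $N\to\infty$. Now Lemma \ref{lem_atoms} gives decompositions
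\[
f=\sum_{S\in\cd}f_S,\qquad g=\sum_{G\in\cd'}g_G,
\]
of which the first depends only on $\cd$ and the second only on $\cd'$. From now on, $\cf,\alpha_F,a_F$ refer to $f$, and $b_G$ refers to $g$. Let $\cg$ be the finite collection of the good cubes $G\in\cd'$ with $b_G>0$.

\begin{proposition}[One half of the pairing]\label{prop_half}
Let $\ca\subseteq\cd$ and $\iota\in\{1,2\}$. Then
\[
\Big|\sum_{G\in\cg}\ \sum_{S\in\ca:\,\ell(S)\geq\iota\ell(G)}\angles{Tf_S,g_G}\Big|
\lesssim_r\fT+\eta^{-n}\fA+\fN\Big(\sum_{G\in\cd'}\norm{1_{\Delta_G}g_G}_{q'}^{q'}\Big)^{1/q'}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By the last assertion of Lemma \ref{lem_atoms}, discarding the atoms of $f$ and $g$ on the cubes that are not good changes the pairing, in expectation, by at most $C(2^{-r\gamma/p}+2^{-r\gamma/q'})\fN$. Here $C$ does not depend on $r$.

For the good atoms with $\ell(S)\geq\ell(G)$ we use Proposition \ref{prop_half} with $\iota=1$. For those with $\ell(G)\geq2\ell(S)$ we use it with $\iota=2$ for the operator $T^*$ and the exponents $q'\leq p'$. The expectations of the terms containing $\fN$ are at most $C_r(\eta^{1/q'}+\eta^{1/p})\fN$. Choosing first $r$ large and then $\eta$ small gives \eqref{eq_goal}.
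\end{proof}

The rest of this section proves Proposition \ref{prop_half}. The dyadic systems are now fixed, and implicit constants may depend on $r$.

\subsection{Separated and adjacent cubes}
With the functions $\varphi_Q$ of Section \ref{sec_generation}, the sum to be estimated is
\[
\sum_{G\in\cg}\ \sum_{Q:\,\ell(Q)\geq\iota\ell(G)/2}\angles{T\varphi_Q,g_G}.
\]
For the smallest size of $Q$, only the second summand of $\varphi_Q$ is present. It obeys the same bounds, so we do not indicate this. We write
\[
G\prec Q\quad\text{if}\quad G\subseteq Q\ \text{ and }\ \ell(Q)>2^r\ell(G).
\]
The pair $(Q,G)$ is \emph{nested} if $G\prec Q$. It is \emph{adjacent} if $\ell(Q)\leq2^r\ell(G)$ and $\dist(Q,G)\leq\ell(Q)$. Otherwise it is \emph{separated}.

For a separated pair, let $\ell(G)=2^{-i}\ell(Q)$, and let $j\geq0$ be the least integer with $\dist(Q,G)\leq2^j\ell(Q)$. Let $P$ be the ancestor of $Q$ of side length $2^j\ell(Q)$. Then $G\subseteq9P$. Since $g_G$ has integral zero,
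\[
\abs{\angles{T\varphi_Q,g_G}}\lesssim\frac{\ell(G)\norm{\varphi_Q}_{L^1(\sigma)}\norm{g_G}_{L^1(\omega)}}{\dist(Q,G)^{n+1}}
\lesssim2^{-i/2-j}\,\frac{\norm{\varphi_Q}_{L^1(\sigma)}\norm{g_G}_{L^1(\omega)}}{\ell(P)^n},
\]
where \eqref{eq_good} is used if $j=0$. For fixed $i,j,P$, the cubes $Q$ are disjoint, and so are the cubes $G$. By H\"older's inequality, their contribution is at most a constant times
\[
2^{-i/2-j}\,\fA\,\Big(\sum_{Q\subseteq P}\norm{\varphi_Q}_p^p\Big)^{1/p}\Big(\sum_{G\subseteq9P}b_G^{q'}\Big)^{1/q'},
\]
where both sums run over cubes of the prescribed sizes. Summing over $P$ by H\"older's inequality, and then over $i\geq-1$ and $j\geq0$, we obtain the bound $C\fA$.

For an adjacent pair, split $g_G$ into its restrictions to $Q$, to $\Delta_G\setminus Q$, and to the remaining set, whose distance from $Q$ is at least $\eta\ell(Q)$. Using on these parts the testing condition, the norm $\fN$, and the size of the kernel, we get
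\[
\abs{\angles{T\varphi_Q,g_G}}\lesssim\norm{\varphi_Q}_\infty\sigma(Q)^{1/p}\big(\fT b_G+\fN\norm{1_{\Delta_G}g_G}_{q'}+\eta^{-n}\fA b_G\big).
\]
Each cube belongs to boundedly many adjacent pairs. By \eqref{eq_pieces}, their sum has the required bound.

\subsection{Nested cubes}
For a continuous function $h$ with values in $Y$ or $\br$, define the seminorms
\[
\nu_G(h):=\frac1{b_G}\inf_c\int\abs{h-c}\abs{g_G}\domega,\qquad
N_Q(h):=\Big(\sum_{G\in\cg:\,G\prec Q}\nu_G(h)^q\Big)^{1/q},
\]
where the infimum is over constants. Then $\abs{\angles{h,g_G}}\leq b_G\nu_G(h)$ and $\nu_G(h)\leq\omega(G)^{1/q}\osc_Gh$. By \eqref{eq_bessel} for $g$,
\begin{equation}\label{eq_Nq}
N_Q(h)\lesssim\norm{1_Qh}_q.
\end{equation}
For a $C^1$ function, let $R_Q(h):=\sqrt d\,\ell(Q)\sup_Q\abs{\nabla h}$. If $G\prec Q$, then
\begin{equation}\label{eq_NR}
\nu_G(h)\leq\frac{\ell(G)}{\ell(Q)}R_Q(h)\,\omega(G)^{1/q},\qquad\text{and hence}\qquad N_Q(h)\leq R_Q(h)\,\omega(Q)^{1/q}.
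\end{equation}
Below, $\norm\cdot_{\ell^q}$ denotes the norm of a sequence indexed by $G\in\cg$. It suffices to prove that
\begin{equation}\label{eq_nested}
\Big\|\nu_G\Big(T\sum_{Q:\,G\prec Q}\varphi_Q\Big)\Big\|_{\ell^q}\lesssim\fT+\fA.
\end{equation}

Only the cubes $G\prec F_0$ contribute. Let $F(G)$ be the minimal $F\in\cf$ with $G\prec F$. Then
\[
\sum_{Q:\,G\prec Q}\varphi_Q=1_{F(G)}\sum_{Q:\,G\prec Q}\varphi_Q+\sum_{F'\in\cf\setminus\{F_0\}:\,G\prec F'}\psi_{F'}.
\]
On $G$, the image under $T$ of the first term is bounded in norm by $v_{F(G)}$. By \eqref{eq_bessel}, Lemma \ref{lem_generation} and \eqref{eq_carleson}, it contributes at most $C(\sum_F\norm{v_F}_q^q)^{1/q}\lesssim\fT$ to \eqref{eq_nested}. It remains to prove that
\begin{equation}\label{eq_remote}
\Big\|\sum_{F':\,G\prec F'}\nu_G(T\psi_{F'})\Big\|_{\ell^q}\lesssim\fT+\fA.
\end{equation}
For the individual terms, \eqref{eq_Nq} and Lemma \ref{lem_generation} give
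\begin{equation}\label{eq_individual}
\sum_{F'}N_{F'}(T\psi_{F'})^q\lesssim\fT^q.
\end{equation}

\subsection{Heavy and light cubes}
By \eqref{eq_gamma}, we can fix $\mu$ with $np'<\mu<(1-2\gamma)(n+m)$.

\begin{definition}[Heavy cubes]
Let $F\in\cf$. A cube $J\in\cd$, $J\subseteq F$, is \emph{$F$-heavy} if, for every $P\in\cd$ with $P\supseteq F$,
\begin{equation}\label{eq_heavy}
\dist(J,\partial P)\geq\ell(J)^{2\gamma}\ell(P)^{1-2\gamma}\quad\text{and}\quad
\sigma(J)\geq\Big(\frac{\ell(J)}{\ell(P)}\Big)^{\mu}\sigma(P).
\end{equation}
The other dyadic subcubes of $F$ are \emph{$F$-light}.
\end{definition}

Note that an $F'$-heavy cube is also $F$-heavy whenever $F'\subseteq F$. For $G\prec Q\subseteq F$, write
\[
I(G,Q,F):=\alpha_F\Big(\frac{\ell(G)}{\ell(Q)}\Big)^{1/4}\Theta(Q)\,\omega(G)^{1/q}.
\]

\begin{lemma}[Absolutely summable terms]\label{lem_light}
For every $\varepsilon>0$,
\begin{equation}\label{eq_geometric}
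\Big\|\sum_{F\in\cf}\ \sum_{Q:\,G\prec Q\subseteq F}\Big(\frac{\ell(G)}{\ell(F)}\Big)^{\varepsilon}\alpha_F\,\sigma(Q)^{1/p}\Big(\frac{\omega(G)}{\omega(Q)}\Big)^{1/q}\Big\|_{\ell^q}\lesssim_\varepsilon1.
\end{equation}
Moreover,
\begin{equation}\label{eq_light}
\Big\|\sum_{F\in\cf}\ \sum_{\substack{Q:\,G\prec Q\subseteq F,\\ Q\text{ is $F$-light}}}I(G,Q,F)\Big\|_{\ell^q}\lesssim\fA.
\end{equation}
\end{lemma}

\begin{proof}
Fix $i$ and $j$, and consider the terms of \eqref{eq_geometric} with $\ell(Q)=2^i\ell(G)$ and $\ell(F)=2^j\ell(Q)$. Each $G$ has at most one such term. Summing the $q$th powers over $G$ and then over $Q$ gives at most $2^{-(i+j)\varepsilon q}\sum_Fa_F^q$. Minkowski's inequality and \eqref{eq_carleson} prove \eqref{eq_geometric}.

Let $Q$ be $F$-light, so that one of the conditions \eqref{eq_heavy} fails for $Q$ and some $P\supseteq F$. If the first one fails, then \eqref{eq_good} gives
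\[
\ell(G)^\gamma\ell(P)^{1-\gamma}\leq\dist(G,\partial P)\lesssim\ell(Q)^{2\gamma}\ell(P)^{1-2\gamma}.
\]
Hence $\ell(G)/\ell(Q)\lesssim\ell(Q)/\ell(F)$, and so $(\ell(G)/\ell(Q))^{1/4}\lesssim(\ell(G)/\ell(F))^{1/8}$. If the second one fails, then the Muckenhoupt condition on $P$ improves \eqref{eq_muck} to
\[
\Theta(Q)\,\omega(Q)^{1/q}\leq\fA\,\sigma(Q)^{1/p}\Big(\frac{\ell(Q)}{\ell(F)}\Big)^{\mu/p'-n}.
\]
In both cases $I(G,Q,F)$ is at most $C\fA$ times the corresponding term of \eqref{eq_geometric}, for a suitable $\varepsilon>0$.
\end{proof}

We now sort the terms of \eqref{eq_remote} into three cases. In each case, $F$ denotes the stopping parent of $F'$. The support $F\setminus F'$ of $\psi_{F'}$ is the union of the rings $Q\setminus Q'$, where $F'\subsetneq Q\subseteq F$ and $Q'$ is the dyadic child of $Q$ containing $F'$.

\emph{Case 1: there is no $F$-heavy cube $J$ with $G\prec J$.} Estimating the gradient of the kernel on each ring by \eqref{eq_good}, we obtain
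\[
\nu_G(T\psi_{F'})\lesssim\sum_{F'\subsetneq Q\subseteq F}I(G,Q,F).
\]
All these cubes $Q$ are $F$-light, so \eqref{eq_light} applies.

\emph{Case 2: there is an $F$-heavy cube $J$ with $G\prec J$, but no such $F'$-heavy cube.} Since heaviness passes from smaller stopping cubes to larger ones, this happens for at most one $F'$ for each $G$. Thus \eqref{eq_individual} applies.

\emph{Case 3: there is an $F'$-heavy cube $J$ with $G\prec J$.} We take $J$ maximal. This case is treated next.

\subsection{Passing to polynomials}
Let $J$ be a maximal $F'$-heavy cube. Let $u=u_{F',J}$ be the Taylor polynomial of $T\psi_{F'}$ of degree $m-1$ at the centre of $J$. By the first condition in \eqref{eq_heavy}, for $1\leq j\leq m$,
\begin{equation}\label{eq_derivatives}
\ell(J)^j\sup_J\abs{\nabla^jT\psi_{F'}}\lesssim\alpha_F\sum_{F'\subsetneq Q\subseteq F}\Theta(Q)\Big(\frac{\ell(J)}{\ell(Q)}\Big)^{(1-2\gamma)(n+j)-n}.
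\end{equation}
The second condition gives $\Theta(Q)\leq\Theta(J)(\ell(J)/\ell(Q))^{n-\mu}$. Taking $j=m$ and using Taylor's theorem, we find $\varepsilon\in(0,1)$ such that
\begin{equation}\label{eq_taylor}
R_J(T\psi_{F'}-u)\lesssim\alpha_F\,\Theta(J)\Big(\frac{\ell(J)}{\ell(F')}\Big)^\varepsilon.
\end{equation}
By \eqref{eq_NR}, \eqref{eq_muck}, $\alpha_F\leq\alpha_{F'}$ and \eqref{eq_geometric}, replacing $T\psi_{F'}$ by $u_{F',J}$ in Case 3 costs at most $C\fA$. Also $N_J(T\psi_{F'}-u)\lesssim\fA\alpha_F\sigma(J)^{1/p}$. For fixed $F$ the cubes $J$ are disjoint, so \eqref{eq_individual} yields
\begin{equation}\label{eq_polynomialnorms}
\sum_{F',J}N_J(u_{F',J})^q\lesssim(\fT+\fA)^q.
\end{equation}

All the exponents in \eqref{eq_derivatives} are at least $\frac12$. Choose $Q=Q_{F',J}$ that maximizes $\Theta(Q)(\ell(J)/\ell(Q))^{1/4}$ among the cubes $F'\subsetneq Q\subseteq F$. Then
\begin{equation}\label{eq_gradient}
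R_J(u_{F',J})\lesssim\alpha_F\,\Theta(Q)\Big(\frac{\ell(J)}{\ell(Q)}\Big)^{1/4}.
\end{equation}
Hence $\nu_G(u_{F',J})\lesssim I(G,Q,F)$ for $G\prec J$. The pairs $(F',J)$ for which $Q_{F',J}$ is $F$-light are therefore controlled by \eqref{eq_light}.

Let $\cs$ be the set of the remaining pairs $s=(F',J)$ such that $G\prec J$ for some $G\in\cg$. This set is finite. Write $F_s:=F$, $J_s:=J$ and $Q_s:=Q_{F',J}$. These cubes have two properties:
\begin{itemize}
\item[i)] For each $F$, the cubes $J_s$ with $F_s=F$ are pairwise disjoint.
\item[ii)] If $F_s\supsetneq F_{s'}$ and $J_s\cap Q_{s'}\neq\emptyset$, then $Q_{s'}\subseteq J_s$.
\end{itemize}
To see ii), let $s=(F',J)$. The cube $F_{s'}$ meets $F'$ and so lies in $F'$. The cube $Q_{s'}$ is $F_{s'}$-heavy and hence $F'$-heavy. It is contained in a maximal $F'$-heavy cube, which must be $J$.

Finally, we pass to scalar polynomials. Let $V$ be the space of real polynomials of degree less than $m$, modulo constants. On $V$, the norm $R_J$ and the seminorm $N_J$ are equivalent to Hilbertian ones, with constants depending only on $\dim V$. Diagonalizing these simultaneously, we get a basis $(e_i)$ of $V$ such that every $e=\sum_it_ie_i$ satisfies
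\[
\abs{t_i}R_J(e_i)\lesssim R_J(e),\qquad\abs{t_i}N_J(e_i)\lesssim N_J(e).
\]
Write $u_{F',J}=\sum_iy_ie_i$ modulo constants, with $y_i\in Y$. Composing with a functional that norms $y_i$, we see that the scalar polynomials $\abs{y_i}e_i$ also satisfy \eqref{eq_polynomialnorms} and \eqref{eq_gradient}. Moreover, $\nu_G(u_{F',J})\leq\sum_i\nu_G(\abs{y_i}e_i)$. We apply Proposition \ref{prop_polynomials} below for each $i$, after dividing the polynomials by a constant. This proves \eqref{eq_remote}, and with it Proposition \ref{prop_half}. \qed

\section{Summation of polynomials}\label{sec_polynomials}
We keep the notation of Section \ref{sec_proof}. For cubes $Q'\subseteq Q$ and $u\in V$,
\begin{equation}\label{eq_scaling}
R_{Q'}(u)\leq\frac{\ell(Q')}{\ell(Q)}R_Q(u),\qquad
R_Q(u)\leq C_0\Big(\frac{\ell(Q)}{\ell(Q')}\Big)^mR_{Q'}(u),
\end{equation}
where $C_0=C_0(d,m)\geq1$. The second inequality follows by expanding $\nabla u$ at the centre of $Q'$. Also, $\sum_{Q'}N_{Q'}(u)^q\leq N_Q(u)^q$ for disjoint subcubes $Q'$ of $Q$.

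\begin{proposition}[Summation of polynomials]\label{prop_polynomials}
Let $\cs$ be a finite set. For $s\in\cs$, let $F_s\in\cf$, let $J_s\subsetneq Q_s\subseteq F_s$ be cubes of $\cd$, and let $u_s\in V$. Assume that i) and ii) above hold, and that
\begin{equation}\label{eq_hypothesis}
R_{J_s}(u_s)\leq\Big(\frac{\ell(J_s)}{\ell(Q_s)}\Big)^{1/4}\lambda_s,\qquad\text{where }\lambda_s:=\alpha_{F_s}\Theta(Q_s).
\end{equation}
Write $N_s:=N_{J_s}(u_s)$. Then
\[
\Big\|\sum_{s:\,G\prec J_s}\nu_G(u_s)\Big\|_{\ell^q}^q\lesssim B:=\sum_{s\in\cs}N_s^q+\fA^q\sum_{F\in\cf}a_F^q.
\]
\end{proposition}

\begin{proof}
We say that $s$ is \emph{older} than $s'$ if $F_s\supsetneq F_{s'}$ and $J_s\supseteq Q_{s'}$. By i) and ii), if $s\neq s'$ and $J_s$ meets $J_{s'}$, then one of the two is older than the other. In particular, the cubes $J_s$ are distinct. We may assume that every $N_s$ is positive.

\smallskip
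\emph{Step 1: Degeneracy and nullity.}
Let $\Lambda:=6m+8$, and fix $k_0$ with $2^{k_0}\geq4C_0$. The \emph{degeneracy} $\kappa_s$ is the least number $2^k$, $k\geq k_0$, such that $\lambda_s\omega(J_s)^{1/q}\leq2^kN_s$. By \eqref{eq_NR} and \eqref{eq_hypothesis},
\begin{equation}\label{eq_kappa}
\lambda_s\omega(J_s)^{1/q}\leq\kappa_sN_s\lesssim\lambda_s\omega(J_s)^{1/q},\qquad\ell(Q_s)\leq\kappa_s^4\,\ell(J_s).
\end{equation}
Let $W_s\subseteq V$ be a subspace of the largest possible dimension such that
\begin{equation}\label{eq_null}
N_{J_s}(w)\leq\kappa_s^{-\Lambda}R_{J_s}(w)\,\omega(J_s)^{1/q}\qquad\text{for all }w\in W_s.
\end{equation}
Splitting $\cs$ into $\dim V+1$ parts, we may assume that \emph{all the spaces $W_s$ have the same dimension}.

We say that $G\prec J_s$ is \emph{exceptional for $s$} if
\[
\nu_G(w)>\kappa_s^{-\Lambda/2}R_{J_s}(w)\,\omega(G)^{1/q}\qquad\text{for some }w\in W_s.
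\]
A cube $Q\in\cd$, $Q\subseteq J_s$, is exceptional for $s$ if the same holds with $N_Q(w)$ and $\omega(Q)$ in place of $\nu_G(w)$ and $\omega(G)$. Let $(w_i)$ be an Auerbach basis of $(W_s,R_{J_s})$. An exceptional $G$ has $\omega(G)\lesssim\kappa_s^{\Lambda q/2}\sum_i\nu_G(w_i)^q$, and similarly for $Q$. By \eqref{eq_null},
\begin{equation}\label{eq_exceptional}
\sum_{G\text{ exceptional}}\omega(G)+\sum_{Q}\omega(Q)\lesssim\kappa_s^{-\Lambda q/2}\omega(J_s),
\end{equation}
where $Q$ runs over any disjoint family of exceptional cubes.

\smallskip
\emph{Step 2: Two kinds of errors.}
For each $s$, let $Z_s'$ be any set of cubes $G\prec J_s$, and let $\tilde N_s^q:=\sum_{G\in Z_s'}\nu_G(u_s)^q$. The part of this sum with $\ell(G)=2^{-i}\ell(J_s)$ is at most $\tilde N_s^q$. By \eqref{eq_NR} and \eqref{eq_kappa}, it is also at most $(2^{-i}\kappa_sN_s)^q$. For fixed $i$, each $G$ occurs for at most one $s$. Taking the geometric mean of the two bounds and using Minkowski's inequality in $i$, we obtain
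\begin{equation}\label{eq_gain}
\Big\|\sum_{s:\,G\in Z_s'}\nu_G(u_s)\Big\|_{\ell^q}^q\lesssim\sum_s(\kappa_sN_s\tilde N_s)^{q/2}.
\end{equation}

We use this in two ways. First, define the \emph{zone} $Z_s$ as the set of the non-exceptional $G\prec J_s$ such that
\begin{equation}\label{eq_zone}
\nu_G(u_s)>\kappa_s^{-3}\lambda_s\,\omega(G)^{1/q}.
\end{equation}
If $Z_s'$ consists of the other cubes $G\prec J_s$, then \eqref{eq_NR} and \eqref{eq_exceptional} give
\[
\tilde N_s^q\lesssim\Big(\sum_{i\geq0}\min\{\kappa_s^{-3q},2^{-iq}\}+\kappa_s^{-\Lambda q/2}\Big)\lambda_s^q\omega(J_s)\lesssim\kappa_s^{-2q}\lambda_s^q\omega(J_s)\leq\kappa_s^{-q}N_s^q.
\]
By \eqref{eq_gain}, the terms outside the zones contribute at most $CB$.

Second, call $\cs'\subseteq\cs$ \emph{negligible} if
\begin{equation}\label{eq_negligible}
\sum_{s\in\cs':\,\kappa_s=2^k}\lambda_s^q\,\omega(J_s)\lesssim kB\qquad\text{for every }k\geq k_0.
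\end{equation}
Since $(\kappa_sN_s^2)^{q/2}\lesssim\kappa_s^{-q/2}\lambda_s^q\omega(J_s)$, the inequality \eqref{eq_gain} shows that all the terms with $s$ in a negligible set contribute at most $CB$.

\smallskip
\emph{Step 3: Comparison with the older polynomials.}
For $Q\subseteq J_s$, let
\[
U_s(Q):=\min_{w\in W_s}R_Q(u_s-w).
\]
This quantity obeys both inequalities in \eqref{eq_scaling}, and $U_s(Q)\leq\lambda_s\ell(Q)/\ell(J_s)$. We claim that
\begin{equation}\label{eq_onzone}
\nu_G(u_s)\leq2U_s(Q)\,\omega(G)^{1/q}\qquad\text{if $G\in Z_s$ and $G\prec Q\subseteq J_s$}.
\end{equation}
Indeed, \eqref{eq_zone} and \eqref{eq_NR} force $\ell(Q)>\ell(G)>\kappa_s^{-3}\ell(J_s)$. The minimizer $w$ has $R_Q(w)\leq2\lambda_s$, so $R_{J_s}(w)\leq2C_0\kappa_s^{3m}\lambda_s$. Since $G$ is not exceptional,
\[
\nu_G(w)\leq2C_0\kappa_s^{-4}\lambda_s\,\omega(G)^{1/q}\leq\tfrac12\nu_G(u_s).
\]
Now \eqref{eq_onzone} follows by applying \eqref{eq_NR} to $u_s-w$.

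For $s'\in\cs$ and $Q\subseteq Q_{s'}$, let $U^{s'}(Q)$ be the maximum of $U_s(Q)$ over all $s$ older than $s'$, or zero if there are none. We split $\cs$ according to the ratio $\rho_{s'}:=U^{s'}(J_{s'})/\lambda_{s'}$:
\[
\cs_1:=\{\rho_{s'}\leq\kappa_{s'}^{-4}\},\qquad
\cs_2:=\{\kappa_{s'}^{-4}<\rho_{s'}\leq\kappa_{s'}^{\Lambda}\},\qquad
\cs_3:=\{\rho_{s'}>\kappa_{s'}^{\Lambda}\}.
\]

\smallskip
\emph{Step 4: The class $\cs_1$ is lacunary.}
Let $s,s'\in\cs_1$, with $s$ older, and let $G\in Z_s\cap Z_{s'}$. By \eqref{eq_onzone} and \eqref{eq_zone},
\[
\nu_G(u_s)\leq2\kappa_{s'}^{-4}\lambda_{s'}\,\omega(G)^{1/q}\leq\tfrac12\nu_G(u_{s'}).
\]
So, for each $G$, the sum of $\nu_G(u_s)$ over the $s\in\cs_1$ with $G\in Z_s$ is at most twice its largest term. These terms contribute at most $2^q\sum_sN_s^q$.

\smallskip
\emph{Step 5: The class $\cs_2$ is negligible.}
Let $s'\in\cs_2$ and $\kappa_{s'}=2^k$. By \eqref{eq_scaling} and \eqref{eq_kappa},
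\[
2^{-4k}\leq U^{s'}(Q_{s'})/\lambda_{s'}\leq C_02^{(\Lambda+4m)k}.
\]
Thus this ratio lies in one of $O(k)$ intervals $[2^t,2^{t+1})$. Fix $k$, $t$ and $F=F_{s'}$. For each maximal cube among the corresponding cubes $Q_{s'}$, choose one index $s^*$ that represents it. If $Q_{s'}\subseteq Q_{s^*}$, then by ii) the same indices are older than $s'$ and than $s^*$. Hence
\[
\lambda_{s'}\leq2^{-t}U^{s'}(Q_{s'})\leq2^{-t}U^{s^*}(Q_{s^*})\leq2\lambda_{s^*}.
\]
By i) and \eqref{eq_muck},
\[
\sum_{s'}\lambda_{s'}^q\,\omega(J_{s'})\leq2^q\alpha_F^q\sum_{s^*}\Theta(Q_{s^*})^q\,\omega(Q_{s^*})\leq2^q\fA^qa_F^q.
\]
Summing over $F$ and $t$ proves \eqref{eq_negligible}.

\smallskip
\emph{Step 6: The class $\cs_3$ is negligible.}
Attach each $s'\in\cs_3$ to an older $s$ for which $U_s(J_{s'})=U^{s'}(J_{s'})$. Fix $s$ and a value $\kappa'$ of $\kappa_{s'}$. Let $\mathcal J$ consist of the maximal cubes among the corresponding cubes $J_{s'}$. The cubes $J_{s'}$ are distinct, and $U_s$ decreases at least by half from a cube to its children. Therefore
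\[
\sum_{s'}\lambda_{s'}^q\,\omega(J_{s'})\leq(\kappa')^{-\Lambda q}\sum_{s'}U_s(J_{s'})^q\omega(J_{s'})\lesssim(\kappa')^{-\Lambda q}\sum_{J\in\mathcal J}U_s(J)^q\omega(J).
\]
So \eqref{eq_negligible} follows by summing over $s$, once we prove that
\begin{equation}\label{eq_charge}
\sum_{J\in\mathcal J}U_s(J)^q\,\omega(J)\lesssim(\kappa')^{\Lambda q}N_s^q.
\end{equation}

Write $\kappa:=\kappa_s$. The left-hand side is at most $\lambda_s^q\omega(J_s)\leq\kappa^qN_s^q$, so we may assume that $\kappa>(\kappa')^\Lambda$. The cubes with $U_s(J)\leq\kappa^{-1}\lambda_s$ contribute at most $N_s^q$. By \eqref{eq_exceptional}, the cubes that are exceptional for $s$ contribute at most $CN_s^q$. We show that every remaining cube $J=J_{s'}$ satisfies
\begin{equation}\label{eq_visible}
N_J(u_s)\geq\tfrac12(\kappa')^{-\Lambda}U_s(J)\,\omega(J)^{1/q}.
\end{equation}
Since the cubes of $\mathcal J$ are disjoint, this implies \eqref{eq_charge}.

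For a remaining cube, $U_s(J)>\kappa^{-1}\lambda_s$ gives $\ell(J)>\kappa^{-1}\ell(J_s)$. As $J$ is not exceptional,
\[
N_J(w)\leq C_0\kappa^{m-\Lambda/2}R_J(w)\,\omega(J)^{1/q}\qquad\text{for all }w\in W_s.
\]
Let $v=tu_s+w$ with $t\in\br$ and $w\in W_s$. Then $\abs tU_s(J)\leq R_J(v)$, and so
\[
R_J(w)\leq R_J(v)+\abs t\lambda_s\leq2\kappa R_J(v).
\]
If \eqref{eq_visible} fails, then
\[
N_J(v)\leq\big(\tfrac12(\kappa')^{-\Lambda}+2C_0\kappa^{m+1-\Lambda/2}\big)R_J(v)\,\omega(J)^{1/q}\leq(\kappa')^{-\Lambda}R_J(v)\,\omega(J)^{1/q},
\]
because $2C_0\kappa^{m+1-\Lambda/2}\leq\frac12\kappa^{-1}\leq\frac12(\kappa')^{-\Lambda}$. Thus the space $W_s+\br u_s$ satisfies \eqref{eq_null} for $s'$. Since $U_s(J)>0$, its dimension is $\dim W_s+1=\dim W_{s'}+1$. This contradicts the choice of $W_{s'}$, and the proof is complete.
\end{proof}

\section{Sharpness of the smoothness assumption}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
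By duality, it suffices to consider $m<n/(p-1)$. Let $B$ be the open unit ball. By induction on $L\geq0$, we construct
\begin{itemize}
\item finitely supported measures $\sigma$ and $\omega$ on $B$ with $\fA\leq C_1$, where $C_1$ depends only on $d,n,p$;
\item a kernel $0\leq K\in C_c^\infty(B\times B)$ of smoothness $(m,m^*)$ with $\fT,\fT^*\leq2-2^{-L}$;
\item a function $0\leq h\in C_c^\infty(B)$ with $\norm h_{L^p(\omega)}=1$, and disjointly supported $f_1,\dots,f_L\geq0$ with $\norm{f_j}_{L^p(\sigma)}=1$ and $T(f_j\sigma)\geq h$.
\end{itemize}
Applying $T$ to $\sum_jf_j$ then gives $\fN\geq L^{1/p'}$. For $L=0$, take $\sigma=0$, $\omega=\delta_0$, $K=0$, and $h(0)=1$.

Suppose that the objects are given for $L$. Below, $C$ denotes constants that may depend on them, but not on the parameter $0<\varepsilon<\frac14$. Let $N:=\lceil C\varepsilon^{-mp}\rceil$. For $1\leq i\leq N$, let $r_i:=4^{-i}$ and $\Phi_i(x):=r_i(e_1+\varepsilon x)$. The balls $B_i:=\Phi_i(B)$ are disjoint. Define $w_i:=r_i^{np}/\omega(B)$, and define $v$ by $v^{p-1}w_i=(\varepsilon r_i)^{np}$. Then $v=C\varepsilon^{np'}$ does not depend on $i$. Since $mp<np'$,
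\[
\tau:=Nv\,\sigma(B)\to0\qquad\text{as }\varepsilon\to0.
\]
We assume that $\tau\leq1$. Let
\begin{gather*}
\sigma':=\delta_0+v\sum_i(\Phi_i)_*\sigma,\qquad\omega':=\sum_iw_i(\Phi_i)_*\omega,\qquad h_i:=(Nw_i)^{-1/p}\,h\circ\Phi_i^{-1},\\
K'(x,y):=\sum_i(\varepsilon r_i)^{-n}K(\Phi_i^{-1}x,\Phi_i^{-1}y)+\sum_ih_i(x)\,\chi(4\abs y/r_i).
\end{gather*}
We call the terms of the first sum the copies, and those of the second sum the new terms. All these terms have disjoint supports. The copies satisfy \eqref{eq_kernel} by scaling. On the support of the $i$th new term, $\abs{x-y}\eqsim r_i$, and its derivatives of order $j\leq m$ in $x$, or $j\leq m^*$ in $y$, are at most $CN^{-1/p}\varepsilon^{-m}r_i^{-n-j}$. So $K'$ satisfies \eqref{eq_kernel} if the constant in the definition of $N$ is large enough.

By the choice of $v$, each copy, with its own measures, has the same norm, testing constants and Muckenhoupt constant as the original. Let $h':=\sum_ih_i$, let $f_j':=(Nv)^{-1/p}\sum_if_j\circ\Phi_i^{-1}$ for $j\leq L$, and let $f'_{L+1}:=1_{\{0\}}$. These functions have the required properties for $L+1$.

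Consider a cube $Q$ that meets some ball, and let $B_i$ be the largest one that it meets. If $Q$ meets no other ball and $0\notin Q$, then its Muckenhoupt quotient is at most $C_1$ by induction. Otherwise $\ell(Q)\gtrsim r_i$, $\sigma'(Q)\leq2$ and $\omega'(Q)\lesssim r_i^{np}$, and the quotient is at most $C_1$ if this constant was chosen large enough.

Since $K'\geq0$, it suffices to test on indicators. The new terms add up to at most $h'(x)$. Hence the direct testing norm on $Q$ is at most
\[
\fT\,\sigma'(Q\setminus\{0\})^{1/p}+\sigma'(Q).
\]
If $0\in Q$, this is at most $(\fT\tau^{1/p}+1+\tau)\sigma'(Q)^{1/p}$. If $0\notin Q$, it is at most $(\fT+\tau^{1/p'})\sigma'(Q)^{1/p}$. For the dual condition, let $i$ be the least index such that $\omega'(Q\cap B_i)>0$. Then $r_i^{np}\leq C\omega'(Q)$, and the new terms contribute pointwise at most
\[
\int_Qh'\domega'\leq CN^{-1/p}\sum_{i'\geq i}r_{i'}^{n(p-1)}\leq CN^{-1/p}\omega'(Q)^{1/p'}.
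\]
The total mass of $\sigma'$ is at most $2$, so the new dual constant is at most $\fT^*+CN^{-1/p}$. For small $\varepsilon$, both new testing constants are at most $2-2^{-L-1}$.
\end{proof}

\section{Corollaries}\label{sec_corollaries}
The kernels in this section satisfy \eqref{eq_kernel} up to a multiplicative constant, which we divide out. We may assume that the spaces are non-zero.

\begin{proof}[Proof of Corollary \ref{cor_riesz}]
Let $\fT$ be the supremum of the direct testing constants. By Theorem \ref{thm_main}, it suffices to show that $\fA\lesssim\fT$. Applying the operator to multiples of a single vector, we may assume that $X=\br$. Let $K_{a,b}$ be the kernel, and place the origin at the centre of a cube $Q$. Testing on the functions $1$ and $y_i$, and pairing with the functions $x_i$ and $1$, gives
\[
\iint_{Q\times Q}K_{a,b}(x,y)\cdot(x-y)\dsigma(y)\domega(x)\lesssim\fT\,\ell(Q)\,\sigma(Q)^{1/p}\omega(Q)^{1/q'}.
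\]
The integrand is non-negative. As $a\to0$ and $b\to\infty$, it tends to $\abs{x-y}^{1-n}\gtrsim\ell(Q)^{1-n}$ off the diagonal. The diagonal has product measure zero, since there are no common point masses. Fatou's lemma gives $\fA\lesssim\fT$.
\end{proof}

For $1\leq\varrho\leq\infty$ and $t_0<\dots<t_k$, consider the operator $f\mapsto(\mathcal R_{t_0,t_j}f)_{j=1}^k$. We norm its values by the $\varrho$-variation of the sequence with a zero added at $j=0$. The case $\varrho=\infty$ is equivalent to the maximal truncation.

\begin{corollary}[Maximal and variational truncations]
Under the assumptions of Corollary \ref{cor_riesz}, these operators are bounded from $L^p_X(\sigma)$ to $L^q(\omega)$, uniformly over the sequences $(t_j)$, if and only if they satisfy the conditions \eqref{eq_testing} uniformly.
\end{corollary}

\begin{proof}
The total variation of $t\mapsto\nabla_z^j\big(\chi(\abs z/t)\,z\abs z^{-n-1}\big)$ is at most $C_j\abs z^{-n-j}$, so the kernels satisfy \eqref{eq_kernel} uniformly. The direct testing constant dominates that of $\mathcal R_{t_0,t_k}$. By the previous proof, $\fA$ is controlled, and Theorem \ref{thm_main} applies.
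\end{proof}

Next, let $E$ be a Banach lattice and $\chi_t(z):=t^{-d}\chi(\abs z/t)$. For a finite set $\mathcal T$ of radii, the lattice maximal function $\sup_{t\in\mathcal T}\abs{\chi_t*(f\sigma)}$ is linearized by $f\mapsto(\chi_t*(f\sigma))_{t\in\mathcal T}$. The target is the space $E^{\mathcal T}$ with the norm $\norm{\sup_t\abs{e_t}}_E$. In the unweighted case, Garc\'ia-Cuerva, Mac\'ias, and Torrea \cite{gmt} characterized the boundedness of this operator by $L^\infty$ testing.

\begin{corollary}[Two-weight lattice maximal inequality]
Let $E$ be any Banach lattice, let $1<p\leq q<\infty$, and let $\sigma$ and $\omega$ be locally finite Borel measures. The lattice maximal operators are bounded from $L^p_E(\sigma)$ to $L^q_E(\omega)$, uniformly in $\mathcal T$, if and only if their linearizations satisfy the conditions \eqref{eq_testing} uniformly in $\mathcal T$.
\end{corollary}

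\begin{proof}
Since $\sup_t\abs{\nabla^j\chi_t(z)}\leq C_j\abs z^{-d-j}$, the kernels satisfy \eqref{eq_kernel} with $n=d$. Testing on a constant function with $t=\sqrt d\,\ell(Q)$ gives $\fA\lesssim\sup_{\mathcal T}\fT$.
\end{proof}

For $E=\ell^r$, this characterizes the two-weight Fefferman--Stein inequality. Finally, two weak type inequalities imply the strong type inequality, as they do for positive operators \cite{sawyer}.

\begin{corollary}[Strong type from weak type]
Under the assumptions of Theorem \ref{thm_main},
\[
\fN\lesssim\norm{T(\,\cdot\,\sigma)}_{L^p_X(\sigma)\to L^{q,\infty}_Y(\omega)}+\norm{T^*(\,\cdot\,\omega)}_{L^{q'}_{Y^*}(\omega)\to L^{p',\infty}_{X^*}(\sigma)}+\fA.
\]
\end{corollary}

\begin{proof}
For $\abs f\leq1_Q$, we have
\[
\abs{\angles{Tf,g}}\leq\int_Q\abs{T^*(g\omega)}\dsigma\leq p\,\sigma(Q)^{1/p}\norm{T^*(g\omega)}_{L^{p',\infty}_{X^*}(\sigma)}.
\]
So the second weak norm controls $\fT$. Similarly, the first one controls $\fT^*$.
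\end{proof}

\section{Questions about the borderline of the characterization}
Theorems \ref{thm_main} and \ref{thm_sharp} leave open the case of equality in \eqref{eq_threshold}. This case includes the Lipschitz kernels on the line with $p=q=2$.

\begin{question}[Borderline smoothness]
Does Theorem \ref{thm_main} hold for $p=q$ when $m=n/(p-1)$ or $m^*=n(p-1)$?
\end{question}

The Muckenhoupt condition used here excludes common point masses. For the Hilbert transform on $L^2$, Hyt\"onen \cite{hytonen} removed this restriction by modifying the condition.

\begin{question}[Common point masses]
Does Theorem \ref{thm_main} remain true if $\fA$ is defined by evaluating $\sigma$ and $\omega$ on disjoint neighbouring cubes of equal size?
\end{question}

\begin{thebibliography}{99}

\bibitem{alsu} M. Alexis, J. L. Luna-Garcia, E. T. Sawyer, and I. Uriarte-Tuero. The scalar $T1$ theorem for pairs of doubling measures fails for Riesz transforms when $p$ not $2$. Preprint, 2023.

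\bibitem{gmt} J. Garc\'ia-Cuerva, R. Mac\'ias, and J. L. Torrea. The Hardy--Littlewood property of Banach lattices. \emph{Israel J. Math.}, 83:177--201, 1993.

\bibitem{gp} C. Grigoriadis and M. Paparizos. Counterexample to the off-testing condition in two dimensions. Preprint, 2020.

\bibitem{hanninen} T. S. H\"anninen. Two weight inequality for vector-valued positive dyadic operators by parallel stopping cubes. arXiv:1404.6933, 2014.

\bibitem{hh} T. S. H\"anninen and T. P. Hyt\"onen. Operator-valued dyadic shifts and the $T(1)$ theorem. \emph{Monatsh. Math.}, 180:213--253, 2016.

\bibitem{hytonen} T. P. Hyt\"onen. The two-weight inequality for the Hilbert transform with general measures. \emph{Proc. Lond. Math. Soc.}, 117:483--526, 2018.

\bibitem{lacey} M. T. Lacey. Two-weight inequality for the Hilbert transform: a real variable characterization, II. \emph{Duke Math. J.}, 163:2821--2840, 2014.

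\bibitem{lssu} M. T. Lacey, E. T. Sawyer, C.-Y. Shen, and I. Uriarte-Tuero. Two-weight inequality for the Hilbert transform: a real variable characterization, I. \emph{Duke Math. J.}, 163:2795--2820, 2014. Early versions: arXiv:1201.4319.

\bibitem{lsu} M. T. Lacey, E. T. Sawyer, and I. Uriarte-Tuero. A characterization of two weight norm inequalities for maximal singular integrals with one doubling measure. \emph{Anal. PDE}, 5:1--60, 2012.

\bibitem{lssw} J. Li, C.-Y. Shen, E. Sawyer, and B. Wick. Two-weight T1 theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve. arXiv:2610.16123, 2026.

\bibitem{ntv} F. Nazarov, S. Treil, and A. Volberg. The $Tb$-theorem on non-homogeneous spaces. \emph{Acta Math.}, 190:151--239, 2003.

\bibitem{rsw} R. Rahm, E. T. Sawyer, and B. D. Wick. Weighted Alpert wavelets. \emph{J. Fourier Anal. Appl.}, 27, 2021.

\bibitem{sawyer} E. T. Sawyer. A characterization of two weight norm inequalities for fractional and Poisson integrals. \emph{Trans. Amer. Math. Soc.}, 308:533--545, 1988.

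\bibitem{ssu} E. T. Sawyer, C.-Y. Shen, and I. Uriarte-Tuero. A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition. \emph{Rev. Mat. Iberoam.}, 32:79--174, 2016.

\bibitem{sw} E. T. Sawyer and B. D. Wick. Two weight $L^p$ inequalities for smooth Calder\'on--Zygmund operators and doubling measures. Preprint, 2022.

\bibitem{tolsa} X. Tolsa. A proof of the weak $(1,1)$ inequality for singular integrals with non doubling measures based on a Calder\'on--Zygmund decomposition. \emph{Publ. Mat.}, 45:163--174, 2001.

\bibitem{vuorinen} E. Vuorinen. Two weight $L^p$-inequalities for dyadic shifts and the dyadic square function. arXiv:1504.05759, 2015.

\end{thebibliography}
\end{document}
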